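# Stability of the Calderón problem below one derivative, and the optimal logarithmic rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we prove logarithmic stability for uniformly elliptic conductivities in $W^{s,p}$, where $p>2$ is arbitrary and $s<1$ depends only on $p$, and for conductivities in $C^{0,0.82}$. For conductivities in $C^{1,s-1}$, $1<s<2$, we show that the $L^2$ modulus of stability is exactly of order $|\log\varepsilon|^{-s}$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded Lipschitz domain, and fix $M>1$. A *conductivity* is a measurable function with $M^{-1}\le\gamma\le M$. Let $\Lambda_\gamma$ be the Dirichlet-to-Neumann map of $\operatorname{div}(\gamma\nabla u)=0$. Throughout, $\gamma_1,\gamma_2$ are conductivities with
$$\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_{H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)}\le\varepsilon,\qquad 0<\varepsilon\le\tfrac12. \tag{1}$$

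### Previous results

Alessandrini [1] proved logarithmic stability for smooth conductivities, and Mandache [10] showed that a logarithm is unavoidable. To my knowledge, the lowest regularity at which logarithmic stability is known is that of Caro, García and Reyes [3]. For conductivities bounded in $C^{1,s-1}(\overline\Omega)$, $1<s<2$, and for $0<\delta<1$, they proved
$$\|\gamma_1-\gamma_2\|_{C^{0,\delta}(\overline\Omega)}\le C|\log\varepsilon|^{-(s-1)^2(1-\delta)/(3n^2)}. \tag{2}$$
Larger exponents are known for much smoother coefficients [11].

Uniqueness is known at lower regularity. It holds for $C^1$ conductivities [8], Lipschitz conductivities [4], and $W^{1,n}$ conductivities [7, 5]. Liu [9] proved it for $n=3$ and Hölder exponents above $0.8146\ldots$. Chen, Jiang, Liu and Tao [6] proved it in $W^{1,2}$, and in $W^{s,p}$ when $s-n/p>\sqrt3-1$. They announce the threshold $11/16$ for $n=3$, and they show that uniqueness fails when $sp<1/2$.

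### New results

**Theorem 1.** *Assume one of the following for $j=1,2$:*

*(a) $\|\gamma_j\|_{W^{s,p}(\Omega)}\le M$, where $2<p\le4$ and $s=1-\dfrac{(p-2)^2}{p(p+6)}$;*

*(b) $\|\gamma_j\|_{C^{0,s}(\overline\Omega)}\le M$, where $s=0.82$.*

*Then there are $c,C>0$, depending only on $\Omega,M,s,p$, such that*
$$\|\gamma_1-\gamma_2\|_{L^2(\Omega)}\le C|\log\varepsilon|^{-c}.$$

Part (a) covers $W^{9/10,4}$ and, by embedding, $W^{1,p}$ for every $p>2$. These classes contain discontinuous conductivities. In case (a) even the resulting *uniqueness* theorem is new: $W^{s,p}\not\subset W^{1,2}$ and $s-n/p<1/4$, so these exponents lie in the range left open in [6, Remark 1.3].

By interpolation, part (b) gives logarithmic stability in $C^{0,\delta}$ for conductivities bounded in $C^{0,t}$, whenever $0.82\le t\le1$ and $\delta<t$. This includes Lipschitz conductivities.

**Theorem 2.** *Let $1<s<2$ and $\|\gamma_j\|_{C^{1,s-1}(\overline\Omega)}\le M$. Then*
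$$\|\gamma_1-\gamma_2\|_{L^2(\Omega)}\le C|\log\varepsilon|^{-s}, \tag{3}$$
$$\|\gamma_1-\gamma_2\|_{C^{0,\delta}(\overline\Omega)}\le C|\log\varepsilon|^{-2s(s-\delta)/(n+2s)}\qquad(0<\delta<1). \tag{4}$$
*Estimate (3) is optimal: for every $\varepsilon$, some pair in this class satisfies (1) and $\|\gamma_1-\gamma_2\|_{L^2}\ge c|\log\varepsilon|^{-s}$. The constants depend only on $\Omega,M,s,\delta$.*

The hypotheses here are those of (2). For $n=3$, $s=3/2$ and $\delta=1/2$, estimate (4) replaces the exponent $1/216$ by $1/2$.

I do not claim that the exponents in Theorem 1 or in (4) are optimal. Nor do I obtain stability in $W^{1,2}$, or for Hölder exponents between $\sqrt3-1$ and $0.82$.

### Method and credit

We use complex geometrical optics solutions [13], the localization and averaging of [8], and a smoothed Liouville substitution as in [12, 6, 9]. Solving on a subspace of finite codimension and averaging trace norms is the method of [5]. Retaining the quadratic term in order to gain regularity for the difference of the conductivities appears in [9]; see also [6].

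Theorem 1 rests on estimates in the fourth Schatten class, which need no continuity of the coefficients, and on an $L^2\times L^2\to L^1$ bound for the averaged quadratic term. Theorem 2 rests on an inequality that is linear in the difference and can be iterated over all dyadic frequencies with bounded total loss.

## 2. Extension to $\mathbb R^n$

Implicit constants depend only on the a priori data. Put $a_j=\frac12\log\gamma_j$.

**Lemma 3.** *Under the hypotheses of either theorem, the $a_j$ have uniformly bounded real extensions supported in a fixed compact set containing $\Omega$. Let $B$ be a ball centred at $0$ containing the closed $1$-neighbourhood of that set, and put $\gamma_j=e^{2a_j}$ on $\mathbb R^n$. The extensions can be chosen so that all weak solutions $u_j\in H^1(B)$ of $\operatorname{div}(\gamma_j\nabla u_j)=0$ satisfy*
$$\Big|\int_B(\gamma_1-\gamma_2)\nabla u_1\cdot\nabla\bar u_2\Big|\lesssim\varepsilon^{c}\|u_1\|_{H^1(B)}\|u_2\|_{H^1(B)}. \tag{5}$$
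*In Theorem 2, $\|a_j\|_{C^{1,s-1}(\mathbb R^n)}\lesssim1$. In Theorem 1(a),*
$$\|a_j(\cdot+y)-a_j\|_p\lesssim|y|^s+\varepsilon. \tag{6}$$
*In Theorem 1(b), (6) holds in $L^\infty$.*

*Proof.* The part of the integral in (5) over $\Omega$ is the pairing of $\Lambda_{\gamma_1}-\Lambda_{\gamma_2}$ with the traces of $u_1$ and $\bar u_2$. So (5) holds once $|\gamma_1-\gamma_2|\lesssim\varepsilon^c$ outside $\Omega$.

For Theorem 2, [3, Lemma 2.3] gives uniformly positive extensions, bounded in $C^{1,s-1}$ and equal to $1$ outside a fixed ball, with
$$\|\gamma_1-\gamma_2\|_{L^\infty(\mathbb R^n\setminus\Omega)}\lesssim\sum_{i=0}^1\|\nabla^i(\gamma_1-\gamma_2)\|_{L^\infty(\partial\Omega)}.$$
The right side is $O(\varepsilon^{(s-1)/s})$ by Alessandrini's boundary estimate [2]; see the proof of [3, Proposition 2.4].

In case (a), take bounded, compactly supported $W^{s,p}$ extensions $\tilde a_j$. Since $sp>1$, each of them satisfies, with $f(x)$ denoting the trace,
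$$\int_{\partial\Omega}r^{-n}\int_{B(x,r)}|f(y)-f(x)|^p\,dy\,d\sigma(x)\lesssim r^{sp-1}. \tag{7}$$
Indeed, with the mean over $B(x,r)$ in place of $f(x)$, the left side is at most $Cr^{-n-1}\iint_{|y-y'|<2r}|f(y)-f(y')|^p\lesssim r^{sp-1}$. Telescoping the means over dyadic radii gives (7).

We now use singular solutions, as in [2, 6]. For $x\in\partial\Omega$ and small $r$, choose $y_r$ with $|y_r-x|=r$ and $\operatorname{dist}(y_r,\Omega)\gtrsim r$. Put $H=|\cdot-y_r|^{2-n}$ and $I=\int_\Omega|\nabla H|^2\simeq r^{2-n}$. The probability measure $d\pi=I^{-1}|\nabla H|^2dy$ on $\Omega$ has density $\lesssim r^{n-2}(r+|y-x|)^{2-2n}$. Moreover,
$$\Big(\int\gamma_j^{-1}d\pi\Big)^{-1}\le I^{-1}\langle\Lambda_{\gamma_j}H,H\rangle\le\int\gamma_j\,d\pi .$$
The upper bound is Dirichlet's principle. The lower bound is Cauchy–Schwarz applied to $I=\int_\Omega\nabla H\cdot\nabla u$, where $u$ is the $\gamma_j$-solution with trace $H$.

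By (7), summed over the radii $2^ir$, the middle term tends to $e^{2\tilde a_j(x)}$ in $L^p(\partial\Omega)$ as $r\to0$. Since $\|H\|_{H^1(\Omega)}^2\lesssim I$, the function $\tilde b=\tilde a_1-\tilde a_2$ satisfies $\|\tilde b\|_{L^p(\partial\Omega)}\lesssim\varepsilon$.

By (7) again, the $L^p$ norm of $\tilde b$ on the $r$-neighbourhood of $\partial\Omega$ is $\lesssim r^s+\varepsilon$ for $r\le1$. Hence $a_2=\tilde a_2$ and $a_1=\tilde a_2+1_\Omega\tilde b$ satisfy (6), and they agree outside $\Omega$.

In case (b), start from Hölder extensions. The limit above is then pointwise, so $|\tilde b|\lesssim\varepsilon$ on $\partial\Omega$, and the same construction works. ∎

From now on,
$$b=a_1-a_2,\qquad w=a_1+a_2,\qquad T=c_0|\log\varepsilon|.$$
We use a parameter $\tau\in[\tau_0,T]$, where $\tau_0$ is a large constant. Choose $c_0$ so small that each factor $e^{C\tau}\varepsilon^c$ arising below is $O(T^{-3})$. The upper bounds in both theorems are trivial for bounded $T$, so we assume $T$ is large.

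The symbol $\lessapprox$ means $\lesssim$ up to a fixed power of $\log\tau$. We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f$ and identify Fourier multipliers with their symbols.

## 3. Conjugation and averaging

### 3.1. The conjugated equation

Fix a radial $0\le\eta\in C_c^\infty(B(0,1))$ of integral one. Put
$$f_\rho=\rho^n\eta(\rho\,\cdot)*f,\qquad f^\flat=f_\tau,\qquad f^\sharp=f-f^\flat,\qquad \|f\|_*=\|\min(|D|,\tau)f\|_2 .$$
Let $a$ be $a_1$ or $a_2$, let $h=e^{2a^\sharp}-1$, and let $\theta\in\mathbb R^n$ with $\tau\le|\theta|\le2\tau$. Write $\nabla_\pm=\nabla\pm\theta$. For $u=e^{\theta\cdot x-a^\flat}v$ and $u'=e^{-\theta\cdot x-a^\flat}v'$,
$$\int_B e^{2a}\nabla u\cdot\nabla\bar u'=\int_B\nabla_+v\cdot\nabla_-\bar v'+\langle Vv,v'\rangle, \tag{8}$$
where
$$\langle Vv,v'\rangle=\int h\,\nabla_+v\cdot\nabla_-\bar v'-h\nabla a^\flat\cdot\nabla(v\bar v')+\big(\Delta a^\flat+(1+h)|\nabla a^\flat|^2\big)v\bar v' .$$
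Thus $u$ solves the conductivity equation if $(\ell+V)v=0$, where
$$\ell(\xi)=|\xi|^2-|\theta|^2-2i\theta\cdot\xi.$$
Replacing $\theta$ by $-\theta$ replaces $\ell$ and $V$ by their adjoints.

The operator $V$ is a finite sum of terms $\tau^2Z'^*fZ$. Here and below, $Z$ and $Z'$ denote any of the operators $1$ and $\tau^{-1}(\partial_i\pm\theta_i)$. The coefficients $f$ are supported in $B$ and *do not depend on $\theta$*. There are two kinds:

- the *linear* coefficients $2a^\sharp$ and $\tau^{-2}\Delta a^\flat$;
- the *nonlinear* coefficients $h-2a^\sharp$, $-\tau^{-1}h\,\partial_ia^\flat$ and $\tau^{-2}(1+h)|\nabla a^\flat|^2$.

We split $V=V^{\rm lin}+V^{\rm nl}$ accordingly, and use the same superscripts for operators built from $V$. Each nonlinear coefficient is a smooth function of $(a^\sharp,\tau^{-1}\nabla a^\flat)$ vanishing to second order at $0$.

The zero set of $\ell$ is the sphere $\Sigma=\{\xi\perp\theta:|\xi|=|\theta|\}$, with surface measure $\sigma$. Put
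$$e_\xi(x)=e^{i\xi\cdot x},\qquad Eg=\int_\Sigma g(\xi)e_\xi\,d\sigma(\xi)\quad(g\in L^2(\Sigma)).$$
For $\xi,\xi'\in\Sigma$ and $k=\xi'-\xi$ we have $\nabla_+e_\xi\cdot\nabla_-\bar e_{\xi'}=-\frac12|k|^2e_{-k}$. Hence $E^*VE$ has kernel $\hat q(\xi'-\xi)$, where
$$q=\Delta a+|\nabla a^\flat|^2+\mathfrak r,\qquad \mathfrak r=\Delta(\tfrac h2-a^\sharp)+\operatorname{div}(h\nabla a^\flat)+h|\nabla a^\flat|^2. \tag{9}$$

### 3.2. Localization

Let $d(\xi)=\operatorname{dist}(\xi,\Sigma)$, so that $|\ell|\simeq d(\tau+d)$. Define the multipliers
$$A=|\ell|^{-1/2},\quad J=\ell/|\ell|,\quad W=\min(1+d,\tau),\quad\Gamma=\langle\xi/\tau\rangle^{-n},\quad\chi=1_{[-C_0\tau,C_0\tau]^n}.$$
The constant $C_0\ge10$ is fixed in Section 5. Fix a real $\phi\in C_c^\infty$ equal to $1$ on $2B$. We write $O(1)$ for operators whose norms are bounded uniformly in $\tau$ and $\theta$. The next lemma is a form of [8, Lemma 2.2].

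**Lemma 4.**
$$\phi ZA=(\tau W)^{-1/2}O(1),\qquad\phi ZA\chi=(\tau W)^{-1/2}\Gamma\,O(1),\qquad\phi ZE=W^{-1}\Gamma\,O(1),$$
$$\phi Z\ell^{-1}Z'^*\phi=(\tau W)^{-1}O(1)=O(1)(\tau W)^{-1}.$$

*Proof.* Call a positive weight $\omega$ moderate if $\omega(\xi)\le C\langle\xi-\xi'\rangle^C\omega(\xi')$. Products of powers of $W$ and $\Gamma$ are moderate, and so is $\tau+|\ell|\simeq\tau W\langle\xi/\tau\rangle^2$.

Suppose that a measure $\mu$ satisfies $\mu(B(\xi,1))\lesssim m(\xi)$, with $m$ moderate. By Cauchy–Schwarz, $|\hat\phi*(z\mu)|^2\lesssim m\,\big(|\hat\phi|*(|z|^2\mu)\big)$. Therefore, for moderate $\omega$,
$$\|\omega m^{-1/2}\,\hat\phi*(z\mu)\|_{L^2}\lesssim\|\omega z\|_{L^2(\mu)}.$$
The choice $\mu=\sigma$, $m=1$, $\omega=W\Gamma^{-1}$ gives the third claim.

Since $\Sigma$ has codimension two, we may also take $\mu=|\ell|^{-1}d\xi$ and $m=(\tau+|\ell|)^{-1}$. This gives
$$\omega(\tau W)^{1/2}\phi ZA\,\omega^{-1}=O(1).$$
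The choices $\omega=1$ and $\omega=\Gamma^{-1}$ give the first two claims. For the last, write $\ell^{-1}=AJ^{-1}A$ and use $\omega=W^{\pm1/2}$. ∎

### 3.3. Exact solutions

Define the bounded operators
$$K=AVA,\qquad S=AVE,\qquad\tilde S=AV^*E.$$
A subscript $j$ indicates that $a=a_j$.

**Lemma 5.** *Suppose that $K_j-K_j'$ has finite rank and $(J+K_j')^{-1}=O(1)$. Put*
$$U=E-A(J+K_1')^{-1}S_1,\qquad\tilde U=E-A(J^*+K_2'^*)^{-1}\tilde S_2,$$
$$\mathcal S_j=E^*V_jE-\tilde S_j^*(J+K_j')^{-1}S_j .$$
*There are orthogonal projections $\Pi_j$ on $L^2(\Sigma)$ with $\dim\ker\Pi_j\le\operatorname{rank}(K_j-K'_j)$ such that $(\ell+V_1)U\Pi_1=0$, $(\ell+V_2)^*\tilde U\Pi_2=0$, and*
$$\Pi_2\tilde U^*(V_1-V_2)U\Pi_1=\Pi_2(\mathcal S_1-\mathcal S_2)\Pi_1.$$
*This operator has trace norm $O(T^{-3})$.*

*Proof.* Let $z_1=-(J+K_1')^{-1}S_1g_1$, and let $\Pi_1$ project onto the set of $g_1$ with $(K_1-K_1')z_1=0$. For such $g_1$, the function $v_1=Eg_1+Az_1$ satisfies $AV_1v_1=-Jz_1$. Hence $(\ell+V_1)v_1=0$. Define $z_2,\Pi_2,v_2$ in the same way, so that $AV_2^*v_2=-J^*z_2$.

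These two relations give $\langle V_1v_1,Az_2\rangle=\langle Az_1,V_2^*v_2\rangle$. Therefore
$$\langle(V_1-V_2)v_1,v_2\rangle=\langle V_1v_1,Eg_2\rangle-\langle Eg_1,V_2^*v_2\rangle=\langle(\mathcal S_1-\mathcal S_2)g_1,g_2\rangle .$$

Put $u_1=e^{\theta\cdot x-a_1^\flat}v_1$ and $u_2=e^{-\theta\cdot x-a_2^\flat}v_2$. In $\int_B\gamma_1\nabla u_1\cdot\nabla\bar u_2$ we may replace $u_2$ by $e^{-\theta\cdot x-a_1^\flat}v_2$, which has the same trace on $\partial B$. The symmetric replacement is allowed for $\gamma_2$. By (8), $\langle(V_1-V_2)v_1,v_2\rangle$ equals the integral in (5).

The map $E$ is Hilbert–Schmidt into $H^1(B)$, with norm polynomial in $\tau$. So the maps $g_j\mapsto u_j\in H^1(B)$ have Hilbert–Schmidt norm at most $e^{C\tau}$. By (5), the trace norm is $\lesssim e^{C\tau}\varepsilon^c$. ∎

### 3.4. Averaged Schatten norms

Let $\theta/\tau$ be random, with a fixed smooth radial density compactly supported in $\{1<|x|<2\}$. For operators depending on $\theta$, put
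$$[X]_q=\big(\tau^{2-n}\,\mathbb E\operatorname{tr}|X|^q\big)^{1/q},\qquad[X]_\infty=\sup_\theta\|X\|.$$
These norms obey Hölder's inequality and complex interpolation. All auxiliary projections and truncations we use come from the Borel functional calculus, so they are measurable in $\theta$.

Consider the rotation-invariant measure
$$\tau^{2-n}\,\mathbb P(d\theta)\,d\sigma(\xi)\,d\sigma(\xi'). \tag{10}$$
For $|\theta|=t$ and fixed $\xi$, the chord length $r=|\xi'-\xi|$ has distribution $c_nr^{n-3}(1-r^2/4t^2)^{(n-4)/2}dr$ on $(0,2t)$. Thus $k=\xi'-\xi$ has density
$$\mathsf d(k)=c_n'|k|^{-2}\,\mathbb E\Big[(t/\tau)^{n-2}\big(1-|k|^2/4t^2\big)^{(n-4)/2}1_{|k|<2t}\Big]. \tag{11}$$
Hence $|k|^2\mathsf d(k)$ is a fixed function of $k/\tau$. It is smooth and positive for $|k|<2\tau$. It is bounded everywhere; for $n=3$ this uses the average in $t$.

**Lemma 6.** *Let $f$ be independent of $\theta$, and let $2\le q<\infty$. Then*
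$$[fW^{-2/q}\Gamma]_q\lessapprox\|f\|_q, \tag{12}$$
$$[W^{-1}fW^{-1}\Gamma]_2\lessapprox\|f\|_{H^{-1}}+\tau^{-1}\|f\|_2. \tag{13}$$
*If $f=\tau^{-1}\operatorname{div}F$, then also*
$$[W^{-2/q}fW^{-2/q}\Gamma]_q\lessapprox\tau^{-2/q}(\|f\|_q+\|F\|_q). \tag{14}$$

*Proof.* Let $\omega_0(\xi)=\langle\xi\rangle^{-n}1_{|\xi|\le\tau}$, so that $\|\omega_0\|_1\lessapprox1$. If $d(\xi)\le\tau/4$, the ball $B(\xi,2+2d)$ meets $\Sigma$ in measure $\gtrsim(1+d)^{n-2}$. Therefore
$$W^{-2}\lesssim\tau^{-2}+\omega_0*\sigma .$$
In particular $\int W^{-2}\Gamma^2\lessapprox\tau^{n-2}$. This is (12) for $q=2$. Interpolation with the trivial bound for $q=\infty$ gives (12).

The square of the left side of (13) is a constant times $\int|\hat f(k)|^2I(k)\,dk$, where
$$I(k)=\tau^{2-n}\,\mathbb E\int W(\xi+k)^{-2}W(\xi)^{-2}\Gamma(\xi)^2\,d\xi\lessapprox\tau^{-2}+\omega_0*\omega_0*\mathsf d(k).$$
Splitting at $|\xi-k|=\langle k\rangle/2$ shows that $\int\omega_0(\xi)|k-\xi|^{-2}d\xi\lessapprox\langle k\rangle^{-2}$. So $I(k)\lessapprox\tau^{-2}+\langle k\rangle^{-2}$, which is (13).

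For an arbitrary pair $(f,F)$, set $\tilde f=f^\sharp+\tau^{-1}\operatorname{div}F^\flat$. Consider the analytic family $(f,F)\mapsto W^{-z}\tilde fW^{-z}\Gamma$. For $\operatorname{Re}z=0$ it is bounded from $L^\infty$ to $[\,\cdot\,]_\infty$. For $\operatorname{Re}z=1$ it has norm $\lessapprox\tau^{-1}$ from $L^2$ to $[\,\cdot\,]_2$, by (13). Stein's interpolation theorem gives (14), because $\tilde f=f$ when $f=\tau^{-1}\operatorname{div}F$. ∎

## 4. Proof of Theorem 2

In this section $1<s<2$. Then $|\nabla a_j^\flat|\lesssim1$, and all coefficients of $V_j$ are $O(\tau^{-s})$ in $L^\infty$.

**Step 1: the solutions.** By Lemma 4, $\|K_j\|\lesssim\tau^{1-s}$ and $\|S_j\|\lesssim\tau^{3/2-s}$. So Lemma 5 applies with $K_j'=K_j$ and $\Pi_j=1$, and $\phi ZU=O(1)$. Put $Y=\phi ZU$ and $Y_0=\phi ZE$. Since $U-E=-\ell^{-1}V_1U$, Lemma 4 gives
$$\|W(Y-Y_0)\|\lesssim\tau^{1-s}. \tag{15}$$

We also claim that, for $f$ supported in $B$,
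$$[fY]_2\lessapprox\|f\|_2. \tag{16}$$
Let $v=Ug$ with $\|g\|=1$. Then $\|W\phi v\|_2\lesssim1$, and so
$$\|\chi\phi v\|_\infty\lessapprox\tau^{(n-2)/2},\qquad\|(1-\chi)\phi v\|_2\lesssim\tau^{-1}.$$
Thus, for $x_0\in B$, the quadratic mean of $v$ over $B(x_0,1/\tau)$ is $\lessapprox\tau^{(n-2)/2}$. On this ball, $e^{\theta\cdot(x-x_0)-a_1^\flat}v$ solves a conductivity equation with a uniformly $C^1$ coefficient. The interior gradient estimate gives $|Zv(x_0)|\lessapprox\tau^{(n-2)/2}$. The squared Hilbert–Schmidt norm of $fY$ is $\int|f(x)|^2\sup_{\|g\|=1}|Yg(x)|^2dx$, so (16) follows.

The same bounds hold for $\tilde Y=\phi Z'\tilde U$ and $\tilde Y_0=\phi Z'E$.

**Step 2: an estimate linear in $b$.** Every coefficient $f$ of $V_1-V_2$ satisfies
$$\|f\|_{H^{-1}}+\tau^{-1}\|f\|_2\lesssim\tau^{-2}\|b\|_* . \tag{17}$$
Indeed, the linear ones have $|\hat f(k)|\lesssim\min(1,|k|^2/\tau^2)|\hat b(k)|$. The nonlinear ones have $|f|\lesssim\tau^{-1}(|b^\sharp|+\tau^{-1}|\nabla b^\flat|)$.

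Write $Y=Y_1+Y_2$ with $Y_2=(1-\chi)(Y-Y_0)$, and split $\tilde Y$ likewise. By (15),
$$\|W\Gamma^{-1}Y_0\|\lesssim1,\qquad\|W\Gamma^{-1}(Y_1-Y_0)\|\lesssim\tau^{1-s},\qquad\|Y_2\|\lesssim\tau^{-s}.$$
Now
$$\tilde Y^*fY-\tilde Y_0^*fY_0=(\tilde Y_1^*fY_1-\tilde Y_0^*fY_0)+\tilde Y_1^*fY_2+\tilde Y_2^*fY.$$
Apply (13), (12) and (16) to the three terms respectively. By (17), their sum has $[\,\cdot\,]_2$ norm $\lessapprox\tau^{-1-s}\|b\|_*$. Multiply by $\tau^2$, sum over the coefficients, and use Lemma 5. With (9) and (11), we get
$$\|1_{|D|\le\tau}(q_1-q_2)\|_{\dot H^{-1}}\lesssim[E^*(V_1-V_2)E]_2\lessapprox\tau^{1-s}\|b\|_*+T^{-3}. \tag{18}$$

**Step 3: an energy estimate.** Since $n\ge3$, we have $\|f\|_{L^2(B)}\lesssim\|\nabla f\|_2$ on $H^1(\mathbb R^n)$. Dually, $L^2(B)\subset\dot H^{-1}$. The pointwise bound on the nonlinear coefficients in Step 2, together with $|h_j|\lesssim\tau^{-s}$ and $|h_1-h_2|\lesssim|b^\sharp|$, then gives
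$$\|1_{|D|\le\tau}(\mathfrak r_1-\mathfrak r_2)\|_{\dot H^{-1}}\lesssim\tau^{-1}\|b\|_*.$$
Put $b_\le=1_{|D|\le\tau}b$ and $\beta_0=b_\le-b^\flat$, so that $\|\beta_0\|_2\lesssim\tau^{-1}\|b\|_*$. By (9),
$$\begin{aligned}\Delta b_\le+\nabla w^\flat\cdot\nabla b_\le={}&1_{|D|\le\tau}(q_1-q_2-\mathfrak r_1+\mathfrak r_2)+1_{|D|>\tau}(\nabla w^\flat\cdot\nabla b^\flat)\\&+\operatorname{div}(\beta_0\nabla w^\flat)-\beta_0\Delta w^\flat .\end{aligned}$$
Since $|\Delta w^\flat|\lesssim\tau^{2-s}$, every term on the right obeys the bound in (18). Test with $e^{w^\flat}b_\le$, whose gradient has $L^2$ norm $\lesssim\|\nabla b_\le\|_2$. The left side gives $-\int e^{w^\flat}|\nabla b_\le|^2$. Hence
$$\|\nabla b_\le\|_2\lessapprox\tau^{1-s}\|b\|_*+T^{-3}.$$
Let $\mathcal T(\tau)=\|1_{|D|>\tau}b\|_2$. Then $\|b\|_*\le\|\nabla b_\le\|_2+\tau\mathcal T(\tau)$. For large $\tau_0$ we absorb the first term and obtain
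$$\|\nabla b_\le\|_2\lesssim\tau^{1-(s-1)/2}\,\mathcal T(\tau)+T^{-2},\qquad\tau_0\le\tau\le T. \tag{19}$$

**Step 4: iteration.** By (19),
$$\mathcal T(\tau/2)\le\mathcal T(\tau)+2\tau^{-1}\|\nabla b_\le\|_2\le\big(1+C\tau^{-(s-1)/2}\big)\mathcal T(\tau)+C\tau^{-1}T^{-2}.$$
Apply this at $\tau=T,T/2,T/4,\dots$, down to a value $\tau_1\in[\tau_0,2\tau_0)$. The product of the factors is bounded, so $\mathcal T(\tau_1)\lesssim\mathcal T(T)+T^{-2}$. Also $\mathcal T(T)\lesssim T^{-s}$, because $b$ is bounded in $C^{1,s-1}$ and supported in $B$. Using (19) at $\tau_1$, we conclude that
$$\|b\|_{L^2(B)}\lesssim\|\nabla1_{|D|\le\tau_1}b\|_2+\mathcal T(\tau_1)\lesssim T^{-s}.$$
This proves (3).

Bernstein's inequality gives $\|b\|_{C^{0,\delta}}\lesssim\lambda^{n/2+\delta}\|b\|_2+\lambda^{\delta-s}$ for $\lambda\ge1$. The choice $\lambda^{n/2+s}=T^s$ proves (4).

**Step 5: optimality.** This is a radial variant of the idea in [10]. Assume $B(0,3r)\subset\Omega$, and fix a real nonzero $\psi\in C_c^\infty(0,1)$. For $t\in[-1,1]^{2N}$ put
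$$\gamma^t(x)=1+c_1N^{-s}\sum_{i=1}^{2N}t_i\,\psi\big(4N|x|/r-2N-i+1\big).$$
For small $c_1$, these conductivities belong to our class. They equal $1$ outside $B(0,r)$.

Let $P$ range over the unit sphere $S^N$ of the space of real polynomials of degree at most $N$. At least $N$ of the values $P(1),\dots,P(2N)$ are nonzero. Let $t_i(P)$ be the truncation of $LP(i)$ to $[-1,1]$. By compactness we can fix $L$ so large that, for every $P$, at least $N$ of the $t_i(P)$ equal $\pm1$. The map $P\mapsto t(P)$ is odd and continuous, and
$$\|\gamma^{t(P)}-\gamma^{-t(P)}\|_2\gtrsim N^{-s}.$$

On $B_0=B(0,2r)$, the Dirichlet-to-Neumann map of $\gamma^t$ is a scalar on the spherical harmonics of each degree. That scalar depends continuously on $t$ and vanishes in degree $0$. By the Borsuk–Ulam theorem there is $t=t(P)$ such that the maps of $\gamma^{\pm t}$ agree in all degrees up to $N$.

If a harmonic function $H$ contains only degrees above $N$, then $\|\nabla H\|_{L^2(B(0,r))}\le2^{-N}\|\nabla H\|_{L^2(B_0)}$. For a $\gamma$-solution $u$ we have $\langle(\Lambda_\gamma-\Lambda_1)H,u\rangle=\int(\gamma-1)\nabla H\cdot\nabla\bar u$. Hence the two maps on $B_0$ differ by $O(2^{-N})$.

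The same holds on $\Omega$, since both differences are represented by $\int(\gamma^t-\gamma^{-t})\nabla u_1\cdot\nabla\bar u_2$. Taking $N$ to be a sufficiently large multiple of $|\log\varepsilon|$ finishes the proof. ∎

## 5. A trace estimate for rough conductivities

From now on we assume the hypotheses of Theorem 1, and set $p=4$ in case (b). Put
$$\alpha=2-2s,\qquad\kappa=\frac12-\frac1p,\qquad\varrho=\tau^{2-sp},\qquad\beta=\begin{cases}\alpha&\text{in case (a)},\\4s-3&\text{in case (b)}.\end{cases}$$
Then $sp>2$ and $0<\kappa\le\frac14$. A direct computation gives
$$\tau^{-\beta}=\tau^\alpha\varrho^\kappa\ \text{ in case (a)},\qquad\tau^{-\beta}=\tau^\alpha\varrho^{2\kappa}\ \text{ in case (b)}.$$
Define
$$Q=(\tilde S^{\rm lin})^*J^{-1}S^{\rm lin},\qquad\mathcal M=E^*(V_1-V_2)E-(Q_1-Q_2).$$

**Proposition 7.** $[\mathcal M]_1\lessapprox\tau^{-\beta}$.

*Proof.* Write $X\equiv X'$ if $\tau^{2-n}\,\mathbb E\operatorname{rank}(X-X')\lessapprox\varrho$. This relation is compatible with sums, products and adjoints.

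Fix a small constant $\delta_0$. If $[X]_4^4\lessapprox\varrho$, then deleting the singular values above $\delta_0$ gives $X\equiv X^\circ$ with
$$[X^\circ]_\infty\lesssim\delta_0,\qquad[X^\circ]_{1/\kappa}\lessapprox\varrho^\kappa. \tag{20}$$
This follows from Chebyshev's inequality and $1/\kappa\ge4$.

In Steps 1–4 we drop the index $j$. Every estimate for $S$ also holds for $\tilde S$, by the symmetry $\theta\to-\theta$.

**Step 1: the linear part.** Let $\mathfrak a=|a^\sharp|+\tau^{-1}|\nabla a^\flat|$. Each linear coefficient has the form $f=\tau^{-1}\operatorname{div}F$. For $\tau^{-2}\Delta a^\flat$, take $F=\tau^{-1}\nabla a^\flat$. For $a^\sharp$, take $F=\tau^n\mathsf k(\tau\,\cdot)*a$, where
$$\mathsf k(x)=\frac{x}{|S^{n-1}||x|^n}\int_{|y|>|x|}\eta(y)\,dy .$$
Each $f$ and $F$ is the convolution of $a$ with a kernel of mean zero and bounded $L^1$ norm, supported in $|y|\le1/\tau$. By (6), the functions $f$, $F$ and $\mathfrak a$ are bounded, and their $L^q$ norms are
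$$\lesssim\tau^{-s}\quad(q\le p),\qquad\lesssim\tau^{-sp/q}\quad(q\ge p). \tag{21}$$
The nonlinear coefficients are $O(\mathfrak a^2)$, so they also satisfy (21).

Lemma 4, (14) and the bound $W\le\tau$ now give
$$[K^{\rm lin}\chi]_4^4+[\chi K^{\rm lin}]_4^4\lessapprox\varrho,\qquad[S^{\rm lin}]_2+[S^{\rm lin}]_p+[E^*V^{\rm lin}E]_2\lessapprox\tau^{1-s}. \tag{22}$$
For example, $S^{\rm lin}$ is a sum of terms $\tau^{3/2}O(1)W^{-1/2}fW^{-1}\Gamma\,O(1)$. For $2\le q\le p$, such a term has $[\,\cdot\,]_q$ norm $\lessapprox\tau^{3/2}\tau^{2/q-1/2}\tau^{-2/q}\tau^{-s}$.

**Step 2: the nonlinear part.** Write each nonlinear coefficient as $\mathfrak a\,m\,\mathfrak a$ with $m$ bounded. Put $Y=\tau\mathfrak aZA$ and $N=\tau\mathfrak aZE$, and define $Y',N'$ using $Z'$. Then $K^{\rm nl}$, $S^{\rm nl}$ and $E^*V^{\rm nl}E$ are finite sums of terms $Y'^*mY$, $Y'^*mN$ and $N'^*mN$, respectively. By Lemma 4 and (12),
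$$[Y\chi]_4^4\lessapprox\varrho,\qquad[N]_p\lessapprox\tau^{1-s}. \tag{23}$$
Also $\|ZA(1-\chi)\|\lesssim\tau^{-1}$. Hence $Y\equiv Y(1-\chi)+Y^\circ$, where the first term is $O(1)$ and the second satisfies (20). Together with (22), this gives
$$K\equiv K':=K^{\rm h}+K^\circ,\qquad K^{\rm h}=(1-\chi)K(1-\chi),$$
where $K^\circ$ satisfies (20).

Next, $[(1-\chi)Y'^*mN]_2\lesssim\tau\|\mathfrak a^2\|_2\lesssim\tau^{1-sp/2}\le\tau^{1-s}\varrho^\kappa$. Hölder's inequality gives the same bound, up to logarithms, for $(Y'^\circ)^*mN$. So
$$S^{\rm nl}\equiv S',\qquad[S']_2\lessapprox\tau^{1-s}\varrho^\kappa. \tag{24}$$

**Step 3: high frequencies.** Let $z=(1-\chi)z$ and $v=Az$. Since $1+h\simeq1$ and $|\nabla a^\flat|\lesssim\tau$,
$$\begin{aligned}\operatorname{Re}\langle(J+K)z,z\rangle&=\operatorname{Re}\int(1+h)(\nabla_+v-v\nabla a^\flat)\cdot(\nabla_-\bar v-\bar v\nabla a^\flat)\\&\ge c\|\nabla v\|_2^2-C\tau^2\|v\|_2^2 .\end{aligned}$$
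Fix $C_0$ so large that this is $\gtrsim\|z\|_2^2$. Then the block-diagonal operator $J+K^{\rm h}$ has a bounded inverse. For small $\delta_0$ it follows that $G:=(J+K')^{-1}=O(1)$.

The multiplier $\tau^2Z(1-\chi)\ell^{-1}Z'^*$ is uniformly bounded on $L^p$, by Mikhlin's theorem and the boundedness of cube multipliers. Thus, for $\xi\in\Sigma$,
$$\|Z(1-\chi)\ell^{-1}V^{\rm lin}e_\xi\|_p\lesssim\tau^{-s}.$$
The coefficients of $V$ have $L^{1/\kappa}$ norm $\lesssim\tau^{-sp\kappa}\le\varrho^\kappa$. Hölder's inequality therefore gives
$$\|K^{\rm h}J^{-1}AV^{\rm lin}e_\xi\|_2\lesssim\tau^{1-s}\varrho^\kappa.$$
Squaring and integrating over $\Sigma$ bounds $[K^{\rm h}J^{-1}S^{\rm lin}]_2$ by the same quantity. For $K^\circ$ we use (20) and (22). Altogether, $R:=S'-K'J^{-1}S^{\rm lin}$ satisfies
$$[R]_2\lessapprox\tau^{1-s}\varrho^\kappa. \tag{25}$$
So does $\tilde R:=\tilde S'-K'^*J\tilde S^{\rm lin}$.

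**Step 4: expansion.** We have $G(S^{\rm lin}+S')=J^{-1}S^{\rm lin}+GR$, and the analogous identity for $G^*$. Hence
$$\tilde S^*GS\equiv Q+\tilde S'^*J^{-1}S^{\rm lin}+(\tilde S^{\rm lin})^*J^{-1}R+\tilde R^*GR. \tag{26}$$
By (22), (24) and (25), the last term has $[\,\cdot\,]_1$ norm $\lessapprox\tau^\alpha\varrho^{2\kappa}$, and the two middle terms have norm $\lessapprox\tau^\alpha\varrho^\kappa$. This suffices in case (a).

In case (b), note that the sum of the two middle terms is equivalent, under $\equiv$, to
$$E^*\big(V^{\rm nl}\ell^{-1}V^{\rm lin}+V^{\rm lin}\ell^{-1}V^{\rm nl}-V^{\rm lin}\ell^{-1}V\ell^{-1}V^{\rm lin}\big)E. \tag{27}$$
By Lemma 4 and (14), $[\phi Z\ell^{-1}V^{\rm lin}E]_2\lessapprox\tau^{-s}$. Also $[\phi ZE]_2\lesssim1$. In this case the coefficients of $V$ and $V^{\rm nl}$ are $O(\tau^{-s})$ and $O(\tau^{-2s})$ in $L^\infty$. So (27) has $[\,\cdot\,]_1$ norm $\lessapprox\tau^{2-3s}\le\tau^{-\beta}$.

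**Step 5: the exceptional subspace.** Lemma 5 and Step 4 show that $\mathcal M\equiv\mathcal E$ with $[\mathcal E]_1\lessapprox\tau^{-\beta}$. Let $\Pi$ project onto $\ker(\mathcal M-\mathcal E)^\perp$. Then
$$\mathcal M=\mathcal E(1-\Pi)+\mathcal M\Pi,\qquad[\Pi]_q\lessapprox\varrho^{1/q}.$$
By (22) and (23), $\mathcal M$ is the sum of an operator with $[\,\cdot\,]_2\lessapprox\tau^{1-s}$ and one with $[\,\cdot\,]_{p/2}\lessapprox\tau^\alpha$. Therefore
$$[\mathcal M\Pi]_1\lessapprox\tau^{1-s}\varrho^{1/2}+\tau^\alpha\varrho^{2\kappa}\lesssim\tau^{-\beta}.\qquad∎$$

## 6. The averaged quadratic term

For $0<|k|\le\tau$, let $\mathbb E_k$ be the conditional mean for the measure (10), given $\xi'-\xi=k$. Put $z=\frac12(\xi+\xi')-i\theta$. By rotation invariance and (11), $z$ has the conditional law of
$$(t^2-|k|^2/4)^{1/2}\omega_1-it\,\omega_2. \tag{28}$$
Here $(\omega_1,\omega_2)$ is a uniformly distributed orthonormal pair in $k^\perp$. The variable $t/\tau$ is independent of this pair, and has a density in $C_c^\infty(1,2)$ depending smoothly on $|k|^2/\tau^2\in[0,1]$. In particular, $z$ and $-z$ have the same law.

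For $\zeta\in\mathbb R^n$, put $y=\zeta-\xi$ and $y'=\zeta-\xi'=y-k$. Let $m(y)=1-\hat\eta(y/\tau)$. Since $\ell(\xi)=\ell(\xi')=0$, we have
$$\ell(\zeta)=y\cdot y'+2z\cdot y,$$
$$\langle V^{\rm lin}e_\xi,e_\zeta\rangle=\big(m(y)\ell(\zeta)-|y|^2\big)\hat a(y),\qquad\langle V^{\rm lin}e_\zeta,e_{\xi'}\rangle=\big(m(y')\ell(\zeta)-|y'|^2\big)\hat a(-y').$$
So the conditional mean of the kernel of $Q$ is $\widehat{\mathcal Q(a,a)}(k)$, where
$$\widehat{\mathcal Q(f,g)}(k)=\frac{1_{|k|\le\tau}}{(2\pi)^n}\int\mathsf M(y,k)\,\hat f(y)\,\hat g(k-y)\,dy,$$
$$\mathsf M=\mathbb E_k\frac{\big(m(y)\ell(\zeta)-|y|^2\big)\big(m(y')\ell(\zeta)-|y'|^2\big)}{\ell(\zeta)}.$$
The symmetry $z\to-z$ shows that $\mathcal Q$ is symmetric. Thus $\mathcal Q(a_1,a_1)-\mathcal Q(a_2,a_2)=\mathcal Q(w,b)$.

**Corollary 8.** *If $\psi$ is a Schwartz function with spectrum in $|k|\le\tau$, then*
$$\big|\langle\Delta b+\nabla w^\flat\cdot\nabla b^\flat-\mathcal Q(w,b),\psi\rangle\big|\lessapprox\tau^{-\beta}\sum_{i\le2}\|\langle x\rangle^{n+1}\nabla^i\psi\|_\infty .$$

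*Proof.* Put $\hat\varphi=\hat\psi/\mathsf d$. By (11), $\varphi$ is the convolution of $\Delta\psi$ with a fixed Schwartz function at scale $1/\tau$. The bound $\phi E=O(1)$ is invariant under translations of $\phi$. Summing it over unit balls gives
$$\|E^*\varphi E\|\lesssim\|\langle x\rangle^{n+1}\varphi\|_\infty\lesssim\|\langle x\rangle^{n+1}\Delta\psi\|_\infty.$$
The kernel of $E^*\varphi E$ is $\hat\varphi(\xi'-\xi)$. Hence
$$\tau^{2-n}\,\mathbb E\operatorname{tr}\big(\mathcal M(E^*\varphi E)^*\big)=(2\pi)^n\langle q_1-q_2-\mathcal Q(w,b),\psi\rangle .$$
Proposition 7 bounds the left side.

It remains to discard the terms $\mathfrak r_j$ in (9). We have
$$|\langle\mathfrak r_j,\psi\rangle|\lesssim\big(\tau\|\mathfrak a\|_2^2+\tau^2\|\mathfrak a\|_3^3\big)\|\psi\|_{C^2}.$$
The first term in parentheses is $\lesssim\tau^{1-2s}$. The second is $\lesssim\tau^{2-s-sp/2}\le\tau^\alpha\varrho^\kappa$ in case (a), and $\lesssim\tau^{2-3s}$ in case (b). All of these are at most $\tau^{-\beta}$. ∎

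Let $P_\lambda$ be a smooth radial Littlewood–Paley projection to $\lambda/2\le|k|\le2\lambda$. Let $y_\perp$ be the component of $y$ orthogonal to $k$.

**Lemma 9.** *For $1\le\lambda\le\tau/2$,*
$$\|P_\lambda\mathcal Q(f,g)\|_1\lesssim\|f\|_*\|g\|_* . \tag{29}$$
*Moreover,*
$$|\mathsf M|\lesssim\min(|y|,\tau)\min(|y'|,\tau),\qquad\text{and}\qquad|\mathsf M|\lesssim\frac{|y|^2|y'|^2}{\tau|y_\perp|}\ \text{ if }|y|\le\tau. \tag{30}$$

*Proof.* **The region $|y|>20\tau$.** Here $|\ell(\zeta)|\simeq|y|^2\simeq|y'|^2$, and both factors in the numerator of $\mathsf M$ are $O(\tau|y|)$. Locally in $k$, parametrize the pairs in (28) by a rotation depending smoothly on $k/|k|$. Then $|\nabla_k^iz|\lesssim\tau|k|^{-i}$, and so
$$|\nabla_k^i\mathsf M(y,k)|\lesssim\tau^2|k|^{-i}.$$
Fourier inversion in $k$ gives $P_\lambda(k)\mathsf M(y,k)=\int c_x(y)e^{ik\cdot x}dx$ with $\int\sup_y|c_x(y)|\,dx\lesssim\tau^2$. This region thus contributes an integral of translates of
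$$\big(c_x(D)1_{|D|>20\tau}f\big)\big(1_{|D|>\tau}g\big).$$
Cauchy–Schwarz and Plancherel give (29) for this part.

**The region $|y|\le20\tau$.** Here
$$\mathsf M=m(y)m(y')\,y\cdot y'-m(y)|y'|^2-m(y')|y|^2+|y||y'|\Psi,\qquad\Psi=\mathbb E_k\frac{|y||y'|}{\ell(\zeta)} .$$
The first three terms are sums of products of a function of $y$ and a function of $y'$. Since $|m(y)|\lesssim|y|^2/\tau^2$, they satisfy (29) and (30).

Let $\vartheta$ be the angle between $y$ and $y'$, so that $|k||y_\perp|=|y||y'|\sin\vartheta$. Then
$$\Psi=H\Big(\cos\vartheta,\frac{2\tau\sin\vartheta}{|k|}\Big),\qquad H(c_1,c_2)=\mathbb E_k\frac1{c_1+c_2\Xi},$$
where $\tau\Xi=(t^2-|k|^2/4)^{1/2}\nu_1-it\nu_2$ and $\nu$ is uniform on $S^{n-2}$.

The map
$$(t,\nu)\mapsto\big((t^2-|k|^2/4)^{1/2}\nu_1,t\nu_2,\dots,t\nu_{n-1}\big)$$
is a diffeomorphism onto an open subset of $\mathbb R^{n-1}$, because the semi-axes of these ellipsoids have positive derivatives in $t$. Taking a marginal, we see that $\Xi$ has a smooth, even, compactly supported density on $\mathbb C$, depending smoothly on $|k|^2/\tau^2$.

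It follows that $H$ is smooth on $\mathbb R^2\setminus\{0\}$, jointly with the parameter $|k|^2/\tau^2$. For $c_2\ne0$ it is a rescaled convolution of that density with the locally integrable function $1/\Xi$. For $|c_2|\ll|c_1|$ the integrand has no singularity. Also, $H$ is homogeneous of degree $-1$ and even in $c_2$. Hence
$$|\Psi|\lesssim\min\Big(1,\frac{|y||y'|}{\tau|y_\perp|}\Big),$$
which completes the proof of (30).

Take a smooth partition of unity in $\cos\vartheta$, subordinate to the sets $\pm\cos\vartheta>-\frac12$. On these sets use the variable $\mathsf u=y/|y|\mp y'/|y'|$, for which
$$\pm\cos\vartheta=1-|\mathsf u|^2/2,\qquad\sin^2\vartheta=|\mathsf u|^2(1-|\mathsf u|^2/4),\qquad|\mathsf u|^2<3.$$
Each of the two pieces of $P_\lambda(k)\Psi$ equals $\Phi(k,\mathsf u)$ for some $\Phi\in C_c^\infty(\mathbb R^{2n})$. Smoothness at $\mathsf u=0$ follows from the evenness of $H$. By homogeneity,
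$$|\nabla_k^i\nabla_{\mathsf u}^{j}\Phi|\lesssim\lambda^{-i}\,\frac\lambda\tau\Big(\frac\lambda\tau+|\mathsf u|\Big)^{-1-j}.$$
Decompose $\Phi$ smoothly into pieces with $\lambda/\tau+|\mathsf u|\simeq2^l\lambda/\tau$, $l\ge0$. By rescaling, the Fourier transform of the $l$-th piece has $L^1$ norm $\lesssim2^{-l}$. So $\|\hat\Phi\|_1\lesssim1$.

By Fourier inversion, the term $|y||y'|\Psi$ therefore contributes an integral, against a measure of bounded mass, of translates of
$$\big(e^{i\omega\cdot D/|D|}|D|1_{|D|\le20\tau}f\big)\big(e^{\pm i\omega\cdot D/|D|}|D|1_{|D|\le21\tau}g\big),\qquad\omega\in\mathbb R^n.$$
Each such product has $L^1$ norm $\lesssim\|f\|_*\|g\|_*$. ∎

## 7. Proof of Theorem 1

Say that $\mathcal H(r)$ holds if there are $c,C>0$, depending only on $r$ and the a priori data, such that
$$\|1_{|D|>\rho}b\|_2\le C\rho^{-s-r}\qquad\text{for }1\le\rho\le T^c .$$
By (6), both $b$ and $w$ satisfy this bound with $r=0$ and $c=1$.

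### Step 1: $\mathcal H(r)$ holds for some $r>\alpha$

Assume $\mathcal H(r)$ with $0\le r\le\alpha$, and let $8\lambda\le\tau\le T^c$. The bilinear operator $\mathcal N(f,g)=\nabla f^\flat\cdot\nabla g^\flat-\mathcal Q(f,g)$ satisfies (29).

Split $w$ into the frequencies below $8\lambda$, dyadic annuli up to about $\tau$, and the remaining tail. In $P_\lambda\mathcal N(w,b)$, the first piece interacts only with frequencies of $b$ below $10\lambda$. Each annulus interacts only with comparable frequencies, and the tail only with frequencies $\gtrsim\tau$. Hence
$$\|P_\lambda\mathcal N(w,b)\|_1\lessapprox\lambda^{1-s}(1+\lambda^{1-s-r})+\sum_{\rho\le\tau\text{ dyadic}}\rho^{\alpha-r}\lessapprox\lambda^{1-s}+\tau^{\alpha-r}.$$

Apply Corollary 8 to $\psi=\Delta^{-1}P_\lambda\varphi$, where $|\varphi|\le1_{2B}$. The weighted norms of $\psi$ appearing there are $O(1)$. Outside $2B$, the $L^1$ norm of $P_\lambda b$ is $O(\lambda^{-2})$. Taking the supremum over $\varphi$ gives
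$$\|P_\lambda b\|_1\lessapprox\lambda^{-1-s}+\lambda^{-2}\tau^{\alpha-r}+\tau^{-\beta}.$$
Choose $\tau$ by $\tau^{\alpha+\beta-r}=\lambda^2$. Since $\alpha+\beta<1$, this choice is admissible for all large $\lambda$ up to a fixed power of $T$.

Now interpolate with the bound $\lambda^{-s}$ for $P_\lambda b$, which holds in $L^p$ in case (a) and in $L^\infty$ in case (b). This gives $\|P_\lambda b\|_2\lessapprox\lambda^{-s-r'}$, where
$$r'=\iota\min\Big\{1,\ \frac{2\beta}{\alpha+\beta-r}-s\Big\},\qquad\iota=\begin{cases}\dfrac{p-2}{2p-2}&\text{in case (a)},\\[2mm]1/2&\text{in case (b)}.\end{cases}$$
Frequencies beyond the admissible power of $T$ contribute a negative power of $T$, by $\mathcal H(0)$. After decreasing $c$, we obtain $\mathcal H(r'')$ for every $r''<r'$.

We claim that $r'>r$ for all $r\in[0,\alpha]$. It suffices to check that
$$\alpha<\iota\qquad\text{and}\qquad(\alpha+\beta-r)(s+r/\iota)<2\beta. \tag{31}$$

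In case (b), $\alpha=0.36$ and $\beta=0.28$, and
$$(0.64-r)(0.82+2r)\le2.1^2/8<0.56.$$

In case (a), $\beta=\alpha$, and
$$\frac\alpha\iota=\frac{4(p-1)(p-2)}{p(p+6)}.$$
This ratio increases with $p$. It equals $8/27$ at $p=3$ and $3/5$ at $p=4$. With $r=\alpha x$, the second condition in (31) reads $(2-x)(s+x\alpha/\iota)<2$ for $0\le x\le1$.

- For $p\le3$, the left side is less than $(2-x)(1+x/2)\le2$.
- For $3\le p\le4$ we have $s\le26/27$, and $(2-x)(\frac{26}{27}+\frac35x)\le\frac35\big(1+\frac{65}{81}\big)^2<2$.

This proves the claim. By continuity, $r'-r$ has a positive lower bound on $[0,\alpha]$. So finitely many steps give $\mathcal H(r)$ for some $r>\alpha$. Fix such an $r$ with $s+r<2$, and note that $s+r>1$.

### Step 2: an approximate equation

Fix a dyadic $\tau\simeq T^c$ within the range of $\mathcal H(r)$. Put $\rho_0=\tau^{1/(2n+6)}$, and let $|k|\le\rho_0/2$.

Split the integral defining $\widehat{\mathcal Q(w,b)}(k)$ at $|y|=\rho_0$. On the inner part, use the second bound in (30) and the boundedness of $\hat w$ and $\hat b$; the function $|y_\perp|^{-1}$ is locally integrable because $n\ge3$. On the outer part $|y'|\simeq|y|$, and we use the first bound in (30) with Cauchy–Schwarz on dyadic annuli and on the tail $|y|>\tau$. This gives
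$$|\widehat{\mathcal Q(w,b)}(k)|\lesssim\rho_0^{n+3}\tau^{-1}+\rho_0^{\alpha-r}.$$

Let $F=\Delta b+\nabla w_\tau\cdot\nabla b_\tau$ and $\psi\in C_c^\infty(B)$. Apply Corollary 8 and the last estimate to a smooth truncation of $\psi$ to the frequencies $|k|\le\rho_0/2$. For any fixed integer $L>2$, the remainder of $\psi$ has $C^2$ norm $\lesssim\rho_0^{2-L}\|\psi\|_{C^L}$. As a functional on $C^2$, $F$ has norm $\lesssim\tau^\alpha$. So for a large fixed $L$ and some $c_1>0$,
$$|\langle F,\psi\rangle|\lesssim\tau^{-c_1}\|\psi\|_{C^L}. \tag{32}$$

### Step 3: the energy estimate

Take a dyadic $\mu\simeq\tau^{c_1/(2L)}$ and put $\psi=e^{w_\mu}b_\mu$. By (6),
$$\|\psi\|_\infty\lesssim1,\quad\|\nabla\psi\|_4\lesssim\mu^{1-sp/4},\quad\|\Delta\psi\|_2\lesssim\mu^{2-s},\quad\|\psi\|_{C^L}\lesssim\mu^L.$$
For dyadic $\mu\le\rho<\tau$, property $\mathcal H(r)$ and the inequalities $1<s+r<2$ give $\|\nabla b_\rho\|_2\lesssim1$ and
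$$\|b-b_\rho\|_2+\rho^{-1}\|\nabla(b_{2\rho}-b_\rho)\|_2+\rho^{-2}\|\Delta b_\rho\|_2\lesssim\rho^{-s-r}.$$

We compare $F$ with $F'=\Delta b_\mu+\nabla w_\mu\cdot\nabla b_\mu$:
$$F-F'=\Delta(b-b_\mu)+\sum_{\mu\le\rho<\tau}\Big(\nabla w_{2\rho}\cdot\nabla(b_{2\rho}-b_\rho)+\nabla(w_{2\rho}-w_\rho)\cdot\nabla b_\rho\Big).$$
Pair this identity with $\psi$. The term $\Delta(b-b_\mu)$ contributes $O(\mu^{\alpha-r})$. The first summand contributes $O(\rho^{\alpha-r})$. After an integration by parts, the second summand contributes at most a constant times
$$\|w_{2\rho}-w_\rho\|_2\|\Delta b_\rho\|_2+\|w_{2\rho}-w_\rho\|_4\|\nabla\psi\|_4\|\nabla b_\rho\|_2\lesssim\rho^{\alpha-r}+\rho^{-sp/4}\mu^{1-sp/4}.$$

Finally, $\langle F',\psi\rangle=-\int e^{w_\mu}|\nabla b_\mu|^2$. Summing over $\rho$ and using (32), we get
$$\|\nabla b_\mu\|_2^2\lesssim\tau^{-c_1/2}+\mu^{\alpha-r}+\mu^{1-sp/2}.$$
Since $r>\alpha$ and $sp>2$, the right side is bounded by a negative power of $T$. By Poincaré's inequality,
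$$\|\gamma_1-\gamma_2\|_{L^2(\Omega)}\lesssim\|b\|_2\lesssim\|b-b_\mu\|_2+\|\nabla b_\mu\|_2\lesssim T^{-c}.$$
As $T=c_0|\log\varepsilon|$, Theorem 1 follows. ∎
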